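# The critical Lebesgue exponent for eigenvalues of magnetic Schrödinger operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a magnetic Laplacian has no eigenvalues if its field lies in $L^{4/3}(\mathbb R^2)$ or $L^{5/3}(\mathbb R^3)$. No smallness, pointwise decay or flux condition is needed. The exponents are optimal: in every dimension $d\ge2$ we construct a bounded field which belongs to $L^s$ for all $s>(d+2)/3$ and produces an embedded eigenvalue, with no electric potential.

## 1. Introduction

For a real vector potential $A$ on $\mathbb R^d$ write
$$D=\nabla+iA,\qquad B_{jk}=\partial_jA_k-\partial_kA_j,\qquad H_{A,V}=-D^2+V .$$
Fanelli, Krejčiřík and Vega [FKV] sought conditions on the physical field $B$, rather than on $A$, that exclude all eigenvalues. In the plane they obtained this under smallness conditions such as $\int4|x|^2|B|^2|\psi|^2\le b^2\int|D\psi|^2$ with $b<1$.

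**Previous results.** For $A=0$ both the pointwise and the Lebesgue thresholds are known. There are no positive eigenvalues if $V=o(1/|x|)$ (Kato [K]) or if $V\in L^{(d+1)/2}$ (Koch and Tataru [KT]). Examples of Ionescu and Jerison [IJ] show that $(d+1)/2$ cannot be increased.

For magnetic fields the pointwise threshold is known. Ikebe and Saitō [IS] treated $B=O(|x|^{-1-\epsilon})$. Avramska-Lukarska, Hundertmark and Kovařík [AHK] exclude positive eigenvalues when the vector $B(x)x$ vanishes at infinity in a quadratic form sense. This rate is sharp by the examples of Miller and Simon [MS].

These conditions can fail even for $B\in L^1\cap L^\infty$. Koch and Tataru do allow first order terms, but their hypotheses concern $A$ and, as noted in [AHK], exclude nonzero flux in the plane. To my knowledge, the critical Lebesgue exponent for $B$ was not known in any dimension.

**New results.** We determine this exponent, endpoint included, in dimensions two and three.

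**Theorem A.** *Let $d\in\{2,3\}$ and $p=(d+2)/3$. Let $A\in W^{1,p}_{\rm loc}(\mathbb R^d;\mathbb R^d)$ and $V:\mathbb R^d\to\mathbb C$ satisfy*
$$|B|+|V|\le W_1+W_2,\qquad W_1\in L^p(\mathbb R^d),\quad W_2\in L^\infty(\mathbb R^d),\quad W_2(x)=o(1/|x|).$$
*If $\lambda>0$, $u,Du\in L^2$ and $-D^2u+Vu=\lambda u$, then $u=0$.*

The condition $A\in W^{1,p}_{\rm loc}$ is only a choice of gauge. Eigenvalues $\lambda\le0$ of $H_{A,0}$ are excluded by the diamagnetic inequality. Hence:

**Corollary.** *If $B\in L^{4/3}(\mathbb R^2)$ or $B\in L^{5/3}(\mathbb R^3)$, then $H_{A,0}$ has empty point spectrum.*

**Theorem B.** *Let $d\ge2$ and $m\ge1$. There is $A\in C^m(\mathbb R^d;\mathbb R^d)$ such that $B$ tends to zero at infinity, $B\in L^s$ for every $s>(d+2)/3$, and $1$ is an eigenvalue of $H_{A,0}$, embedded in its spectrum $[0,\infty)$. For any one such $s$, the quantity $\|B\|_s+\|B\|_\infty$ can be made arbitrarily small.*

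Thus the magnetic exponent is strictly smaller than the electric exponent $(d+1)/2$. The reason is that a field of size about $1/R$ can guide a wave around a ring of radius $R$ and thickness $R^{1/3}$, at the cost $\int|B|^s\approx R^{(d+2)/3-s}$.

I do not prove the analogue of Theorem A for $d\ge4$. The sharpness claim concerns $B$; when $B=0$, [KT] allows more general $V$.

**Methods.** The main new tool is an inequality for positive tensors (Section 2). It is a stationary relative of the interaction Morawetz and bilinear virial estimates [CKSTT, PV] and of Serre's compensated integrability [Se]. Its exponent also occurs for spectral clusters of Lipschitz metrics [KST]. Section 3 localizes it to shells. Section 4 combines it with Kato's energy function [K] and a weight adapted to $B$. Section 5 proves Theorem B, using Meshkov's idea [M] of switching off one solution where another dominates.

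## 2. An inequality for positive tensors

For $\rho\ge0$ let $\|\rho\|_{(s)}$ be the $\ell^s$ norm of the masses $\int_Q\rho$ of the cubes of a unit grid. Different grids give equivalent norms. Put $q_n=(n+2)/(n-1)$, so $q_1=\infty$, $q_2=4$ and $q_3=5/2$.

**Proposition 1.** *Let $n\in\{1,2,3\}$. Let $\rho\ge0$, a symmetric matrix field $S\ge0$, and $f,h_1,h_2$ be real, integrable and compactly supported on $\mathbb R^n$. Suppose that*
$$\operatorname{div}S=\tfrac14\nabla\Delta\rho+f+\nabla h_1,\qquad \operatorname{tr}S=\rho+\tfrac12\Delta\rho+h_2. \tag{1}$$
*Then $\|\rho\|_{(q_n)}\lesssim\mathcal E:=\|f\|_1+\|h_1\|_1+\|h_2\|_1$.*

*Proof.* Write $q=q_n$. Convolve everything with a strictly positive Schwartz function whose Fourier transform is supported in $|\zeta|\le1/2$, and keep the same names. All functions are now Schwartz, and it suffices to bound $\|\rho\|_q$.

Choose a real radial $\mu\in C_c^\infty$ equal to $(4-2|\zeta|^2)^{-1}$ for $|\zeta|\le1/2$. Set
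$$\sigma=\operatorname{tr}S,\qquad \tau=\mu(-i\nabla)\sigma,\qquad Y=\|\sigma\|_q .$$
Then $\rho=4\mu(-i\nabla)(\sigma-h_2)$. Absorbing the terms with $h_1,h_2$ into $f$, we have
$$\operatorname{div}S=f+\nabla\Delta\tau,\qquad\|f\|_1\lesssim\mathcal E, \tag{2}$$
and we must prove $Y\lesssim\mathcal E$. Note that $\|\sigma\|_\infty+\|\tau\|_q\lesssim Y$.

If $n=1$, then (2) gives $\|\sigma-\tau''\|_\infty\lesssim\mathcal E$. The symbol $1+\zeta^2\mu$ does not vanish for $|\zeta|\le1/2$, so we are done. Now let $n=2,3$. We shall use that $\langle z\rangle^{-3}\in L^{q'}$.

*Step 1: linear multipliers.* Fix $x$ and $R\ge1$. Put $z=x-y$, $\hat z=z/|z|$ and $\varphi=(R^2+|z|^2)^{1/2}$. Since $|\nabla\varphi|\le1$ and $|\Delta^2\varphi|\lesssim\langle z\rangle^{-3}$, testing (2) with $\nabla\varphi$ gives $\int S:\nabla^2\varphi\lesssim\mathcal E+Y$. With $\sigma_\perp=\sigma-\hat z\cdot S\hat z\ge0$, it follows that
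$$\sup_{R\ge1}\frac1R\int_{|z|<R}\sigma\,dy+\int\frac{\sigma_\perp}{|z|}\,dy\lesssim\mathcal E+Y. \tag{3}$$
In the last integral the region $|z|<1$ is controlled by $\|\sigma\|_\infty$.

*Step 2: a multiplier built from $S$.* Let $\Gamma=\log|z|$ and
$$X=\Gamma*(\nabla\sigma-\operatorname{div}S)=\int\frac{\sigma z-Sz}{|z|^2}\,dy,\qquad N=\Gamma*\nabla\Delta\tau .$$
The map $\sigma\mapsto N$ has kernel $O(\langle z\rangle^{-3})$, so $\|N\|_\infty\lesssim Y$. The bounded vector field $\Phi=z\,z_k/|z|^2$ satisfies
$$S:\nabla_z\Phi+\frac{\sigma z_k-(Sz)_k}{|z|^2}=\frac{2\sigma_\perp z_k}{|z|^2},\qquad\operatorname{div}_z\Phi=(n-1)\partial_k\Gamma .$$
Testing (2) with $\Phi$ therefore gives
$$X_k=2\int\frac{\sigma_\perp z_k}{|z|^2}\,dy-\int\Phi\cdot f\,dy-(n-1)N_k .$$
By (3), $\|X\|_\infty\lesssim\mathcal E+Y$.

*Step 3: positivity.* We claim that
$$-\int X\cdot\operatorname{div}S=\iint\nabla^2\Gamma(x-y):\big[\sigma(y)S(x)-S(x)S(y)\big]\,dx\,dy\ \ge0. \tag{4}$$
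Symmetrize in $x,y$. By bilinearity it suffices to check the integrand for $S(x)=\xi\otimes\xi$ and $S(y)=\eta\otimes\eta$. Off the diagonal, $\nabla^2\Gamma=(I-2\hat z\otimes\hat z)/|z|^2$, and $|z|^2$ times the integrand is
$$|\xi|^2|\eta|^2-(\xi\cdot\eta)^2-|\xi|^2(\eta\cdot\hat z)^2-|\eta|^2(\xi\cdot\hat z)^2+2(\xi\cdot\eta)(\xi\cdot\hat z)(\eta\cdot\hat z).$$
This is the Gram determinant of $\xi,\eta,\hat z$, so it is nonnegative. For $n=2$ the distribution $\nabla^2\Gamma$ is a principal value plus $\pi\delta_0I$. The latter contributes $\pi(|\xi|^2|\eta|^2-(\xi\cdot\eta)^2)\ge0$. This proves (4).

By (2), $X=\Gamma*(\nabla(\sigma-\Delta\tau)-f)$, and (4) becomes
$$\int N\cdot\nabla(\sigma-\Delta\tau)\le\int(N-X)\cdot f .$$
Away from the origin $\hat\Gamma=-c|\zeta|^{-n}$ with $c>0$. So the left side is a positive multiple of $\int|\zeta|^{4-n}\mu(1+|\zeta|^2\mu)|\hat\sigma|^2$. With $s=2-n/2>0$ we obtain
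$$\||\nabla|^s\sigma\|_2^2\lesssim\mathcal E(\mathcal E+Y). \tag{5}$$

*Step 4: Hedberg's interpolation argument.* Let $g$ be the Hardy–Littlewood maximal function of $|\nabla|^s\sigma$. The Littlewood–Paley piece of $\sigma$ at frequency $2^j\le1$ is $O(2^{-js}g)$. By (3) it is also $O(2^{j(n-1)}(\mathcal E+Y))$. Sum the smaller of the two bounds. Since $2/q=(n-1)/(s+n-1)$, this gives $\sigma^q\lesssim(\mathcal E+Y)^{q-2}g^2$. By (5), $Y^q\lesssim\mathcal E(\mathcal E+Y)^{q-1}$, and hence $Y\lesssim\mathcal E$. ∎

## 3. Estimates on shells

In Sections 3 and 4, $d\in\{2,3\}$, $p=(d+2)/3$ and $q=q_d=p'$. Note that $d/2<p<2$ and $W^{1,p}_{\rm loc}\subset L^q_{\rm loc}$. We write
$$e=|w|^2+|Dw|^2,\qquad \mathcal D=\frac{x}{|x|}\cdot D+\frac{d-1}{2|x|}.$$

**Local regularity.** Suppose that $-D^2w=a\cdot Dw+bw$ on $\{|x-x_0|<2\}$, and that $\|a\|_\infty+\|b\|_p+\|B\|_p\lesssim1$ there. Then
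$$\int_{|x-x_0|<1}e+\big\||w|\sqrt e\big\|_{L^q(|x-x_0|<1)}\lesssim\int_{|x-x_0|<2}|w|^2. \tag{6}$$
Indeed, choose a gauge on the ball with $\|A\|_{W^{1,p}}\lesssim\|B\|_p$. The equation is then Laplace's equation with a drift in $L^{p^*}$, where $p^*=dp/(d-p)>d$, and a potential in $L^p$. Interior elliptic estimates bound $w$ in $W^{2,p}$. Hence they bound $w$ in $L^\infty$ and $Dw$ in $W^{1,p}\subset L^q$.

This regularity also justifies the differential identities below, by smooth approximation of $w$ in $W^{2,p}$ and of $A$ in $W^{1,p}$.

**The stress tensor.** Suppose that $-D^2v-v=g$. Put $\rho=|v|^2$ and $S_{jk}=\operatorname{Re}(D_jv\,\overline{D_kv})$. Differentiating, and using $[D_j,D_k]=iB_{jk}$, we obtain (1) with
$$h_2=2h_1=\operatorname{Re}(\bar vg),\qquad f_j=\sum_k\operatorname{Re}(iB_{kj}v\,\overline{D_kv})-\operatorname{Re}(\bar gD_jv). \tag{7}$$

**Proposition 2.** *Let $1\le\ell\le r/200$ and $1/r\le\eta\le1$, and put $\Sigma_j=\{\,||x|-r|<j\ell\,\}$. Suppose that on $\Sigma_{100}$*
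$$|D^2w+w|\lesssim\ell^{-1}|\mathcal Dw|+(W+\eta)|w|,\qquad|B|\lesssim W+\eta,$$
*where $W\ge0$ and $\int_{\Sigma_{100}}W^p\le\nu\le1$. Put*
$$m=\int_{\Sigma_{100}}|w|^2,\qquad P=\int_{\Sigma_{100}}|\mathcal Dw|^2,\qquad F_j=\int_{\Sigma_j}W|w|\sqrt e .$$

*(a) If $\nu$ is sufficiently small, then*
$$F_1\lesssim\nu^{1/p}\big(\ell^{-1}\sqrt{Pm}+(\ell^{-2}+\eta)m\big).$$

*(b) If $\nu\ell^2\le\epsilon\le1$ and $\eta\ge\Lambda\nu+\ell/r$ with $\Lambda\ge1$, then*
$$F_1\lesssim(\Lambda^{-1/p}+\epsilon^{1/10})\frac{P+\eta m}{\ell}+\epsilon^{1/10}F_{100}.$$

*The constants depend only on those in the two pointwise hypotheses.*

*Proof.* By (6), $\int_{\Sigma_{20}}e\lesssim m$. For $E\subset\Sigma_{20}$ with $3$-neighbourhood $E'$, (6) and Hölder's inequality give
$$\int_EW|w|\sqrt e\lesssim\nu^{1/p}\big\|1_{E'}|w|^2\big\|_{(q)}. \tag{8}$$

(a) Take a radial cutoff $\chi$ at scale $\ell$, equal to $1$ on $\Sigma_{10}$ and supported in $\Sigma_{20}$. Proposition 1 and (7), applied to $v=\chi w$, give
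$$\big\||v|^2\big\|_{(q)}\lesssim\ell^{-1}\sqrt{Pm}+(\ell^{-2}+\eta)m+\int_{\Sigma_{20}}(\chi^2+\ell^{-2})W|w|\sqrt e .$$
The function $\chi^2+\ell^{-2}$ varies by a bounded factor on balls of radius $2$. So by (6) the last term is $\lesssim\nu^{1/p}(\||v|^2\|_{(q)}+\ell^{-2}m)$. Absorb it and apply (8).

(b) Here we apply Proposition 1 in dimension $d-1$. Let $L=\sqrt{\ell r}$. Cover $\Sigma_1$ by pieces which, in rotated coordinates $(x_1,x')$, have the form $\Sigma_1\cap\{x_1>0,\ |x'|<L\}$. Do this so that the cylinders
$$\mathcal C=\{|x_1-r|<8\ell,\ |x'|<4L\}\subset\Sigma_{20}$$
have bounded overlap. On $\mathcal C$ we have
$$|D_1w|^2\lesssim|\mathcal Dw|^2+(L/r)^2e\le e_0:=|\mathcal Dw|^2+\eta e,\qquad L^{-1}\le\ell^{-1}\sqrt\eta. \tag{9}$$
Define
$$m_{\mathcal C}=\int_{\mathcal C}|w|^2,\qquad M_{\mathcal C}=\int_{\mathcal C}\big(\ell^{-1}\sqrt{e_0e}+e_0+W|w|\sqrt e\big).$$

Choose cutoffs $\chi(x_1)$ and $\psi(x')$ at scales $\ell$ and $L$. Their product is to be supported in $\mathcal C$, and they equal $1$ for $|x_1-r|\le7\ell$ and $|x'|\le3L$ respectively. Write (1) for $v=\psi w$, multiply by $\chi$, and integrate in $x_1$. Then
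$$\bar\rho=\int\chi\rho\,dx_1,\qquad\bar S=\Big(\int\chi S_{jk}\,dx_1\Big)_{j,k\ge2}$$
satisfy (1) on $\mathbb R^{d-1}$. The errors are the integrals of those in (7), together with constant multiples of
$$\int\chi'S_{j1}\,dx_1,\qquad\int\chi'\partial_1\rho\,dx_1,\qquad\int\chi S_{11}\,dx_1 .$$
By (9), all errors have $L^1$ norm $\lesssim M_{\mathcal C}$. Hence $\|\bar\rho\|_{(q_{d-1})}\lesssim M_{\mathcal C}$.

Consider the unit grid cubes that meet $\{|x_1-r|<6\ell,\ |x'|<2L\}$. They cover the $3$-neighbourhood of our piece of $\Sigma_1$. They form columns, indexed by $y\in\mathbb Z^{d-1}$, each containing about $\ell$ cubes. Let $\rho_{i,y}$ be the integral of $|w|^2$ over the $i$th cube of column $y$. Let $a_y$ and $b_y$ be the integrals of $|w|^2$ and $|D_1w|^2$ over that column. Then
$$\|a\|_{\ell^1}\le m_{\mathcal C},\qquad\|a\|_{\ell^{q_{d-1}}}+\|b\|_{\ell^1}\lesssim M_{\mathcal C}.$$
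Since $|\partial_1|w|^2|\le2|w||D_1w|$, we have $\max_i\rho_{i,y}\lesssim a_y/\ell+\sqrt{a_yb_y}$. Therefore
$$\sum_{i,y}\rho_{i,y}^q\lesssim\ell^{1-q}\sum_ya_y^q+\sum_ya_y^{(q+1)/2}b_y^{(q-1)/2}\lesssim\ell^{1-q}m_{\mathcal C}^{q-2}M_{\mathcal C}^2+M_{\mathcal C}^q .$$
For $d=2$ the last step is immediate from $\sup a_y\lesssim M_{\mathcal C}$. For $d=3$ it follows from
$$\sum a^{5/2}\le\Big(\sum a\Big)^{1/2}\Big(\sum a^4\Big)^{1/2},\qquad\sum a^{7/4}b^{3/4}\le\Big(\sum a^7\Big)^{1/4}\Big(\sum b\Big)^{3/4}.$$

Sum over the cylinders and use (8). With $Z=P+\eta m$ we get
$$F_1\lesssim\Big(\frac{\nu m}\ell\Big)^{1/p}\Big(\frac{M^2}m\Big)^{1/q}+\nu^{1/p}M,\qquad M=\ell^{-1}\sqrt{Zm}+Z+F_{100}.$$
Use $\nu m\le Z/\Lambda$ and $\ell\ge1$. The three summands of $M$ contribute, respectively, at most a constant times
$$(\Lambda^{-1/p}+\nu^{1/p-1/2})\frac Z\ell,\qquad\big((\nu\ell)^{1/q}+\nu^{1/p}\ell\big)\frac Z\ell,\qquad\nu^{1/q}\Big(\frac Z\ell+F_{100}\Big).$$
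Since $\nu\ell^2\le\epsilon$, $1/p-1/2\ge1/10$ and $1/q\ge1/4$, this proves (b). ∎

## 4. Proof of Theorem A

By scaling, assume $\lambda=1$. For a small absolute constant $\epsilon_0$, choose $0\le W\in L^p$ such that
$$|B|+|V|+|x|^{-2}\le W+\epsilon_0/|x|\qquad(|x|\ge1/2).$$
Put $\beta(r)=\int_{|x|=r}W^p$ and $\nu(I)=\int_I\beta\,dr$. Then $\beta\in L^1(0,\infty)$.

Apply the weak $(1,1)$ maximal inequality to $\beta1_{[N/2,\infty)}$. It yields $R\in[N,2N]$ at which the maximal function is $\lesssim\nu([N/2,\infty))/N$. Letting $N\to\infty$, we obtain a sequence $R\to\infty$ along which
$$\nu\big([R-t,R+t]\cap[R/2,\infty)\big)\le o(1)\,t/R\quad\text{uniformly in }t>0. \tag{10}$$

We fix a large constant $\Lambda$, to be chosen below, and let $R\to\infty$ along this sequence. Constants implicit in $\lesssim$ and $\approx$ do not depend on $\Lambda$ or $R$. All $o(\cdot)$ bounds are uniform in $r$.

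### 4.1 The weight

For $r\ge R$ set $t=r-R+3R^{1/3}$ and
$$\phi=1+\frac Rt,\qquad U=\frac{\phi''}\phi=\frac{2R}{t^2(t+R)},\qquad K=1+U .$$
For $0<r\le R$ set
$$K(r)=K(R)(R/r)^{1/2}\exp\big(-\Lambda\nu([r,R])\big),\qquad U=K-1,$$
and continue $\phi$ as a solution of $\phi''=U\phi$. For $r>R$ we have $|U'|\le3U/t\le1/(2r)$. Thus, almost everywhere,
$$K'\ge\Big(\Lambda\beta1_{r<R}-\frac1{2r}\Big)K. \tag{11}$$

For large $R$, (10) and the integrability of $\beta$ give
$$U\approx R^{-2/3}+\frac{R-r}R\ \text{ on }[R/2,R],\qquad K\ge\frac54\ \text{ on }(0,R/2],\qquad\inf_{r\le\sqrt R}K\to\infty. \tag{12}$$
In particular $U>0$. So $\phi\ge1$ is decreasing, and $\kappa=-\phi'/\phi$ is positive.

For $r\ge1/2$ define $\ell(r)=U(r)^{-1/2}$ if $r\le R$, and $\ell(r)=t/1000$ if $r>R$. Let $I_r$ and $I_r^*$ be the closed intervals with centre $r$ and radii $\ell=\ell(r)$ and $100\ell$. Call $r$ *inner* if $I_r^*\subset(0,R)$, and *outer* otherwise. For large $R$ we have $\ell\le r/200$ and the following properties.

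1. On $I_r^*$, the functions $U$ and $\ell$ vary by bounded factors, and $\kappa\lesssim1/\ell\lesssim\kappa+1/r$.
2. If $r$ is inner, then $\nu(I_r^*)=o(U(r)/K(r))$, and $|K/K(r)-1|\lesssim\Lambda\nu(I_r^*)+\ell/r$ on $I_r^*$.
3. If $r$ is outer, then $\ell\gtrsim r^{1/3}$, $\nu(I_r^*)=o(\ell/r)$, and $U\lesssim\ell^{-2}$ on $I_r^*$.

To verify these, first let $r\le3R/4$. Then $U\approx K$ and $\ell/r=o(1)$. Also $\nu(I_r^*)=o(1)$: for $r\le\sqrt R$ the interval shrinks, and for $r\ge\sqrt R$ it moves to infinity.

If $3R/4\le r\le R$, then $\ell\lesssim R^{1/3}$, and (12) shows that $U$ varies by a bounded factor on $I_r^*$. If such an $r$ is inner, (10) gives $\nu(I_r^*)=o((R-r)/R)=o(U)$. If it is outer, then $\ell\approx R^{1/3}$. The bounds for outer $r$ now follow from (10) and the explicit formulas; for $r\ge2R$ use $\nu([R,\infty))=o(1)$.

Finally, $\kappa=R/(t(t+R))$ for $r\ge R$. For $r\le R$, solve $\kappa'=\kappa^2-U$ backwards from $r+\ell$, where $\kappa>0$. If $U_-\le U\le U_+$ on $[r,r+\ell]$, comparison gives
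$$\sqrt{U_-}\tanh(\ell\sqrt{U_-})\le\kappa(r)\le\sqrt{U_+}\coth(\ell\sqrt{U_+}).$$
Hence $\kappa(r)\approx1/\ell$.

### 4.2 The energy inequality

The function $w=u/\phi(|x|)$ satisfies $w,Dw\in L^2(|x|>1/2)$ and
$$D^2w+Kw=2\kappa\mathcal Dw+Vw. \tag{13}$$
Let $D_\perp$ be the tangential part of $D$, and let $e_K=|\mathcal Dw|^2+|D_\perp w|^2+K|w|^2$. Denote by $\mathsf m(r)$, $\mathsf P(r)$, $\mathsf T(r)$ the integrals of $|w|^2$, $|\mathcal Dw|^2$, $|D_\perp w|^2$ over the sphere $|x|=r$. They are locally absolutely continuous. Put
$$E=\mathsf P-\mathsf T+K\mathsf m .$$

In polar coordinates, $D^2=\mathcal D^2-\frac{(d-1)(d-3)}{4r^2}+r^{-2}D_\omega^2$. The commutator of $\mathcal D$ and $D_\omega$ is multiplication by a function of size $O(r|B|)$. Differentiate $E$, integrate by parts on the sphere and use (13). This gives
$$E'=4\kappa\mathsf P+K'\mathsf m+\frac2r\mathsf T+O\Big(\int_{|x|=r}(W+\epsilon_0/r)|w|\sqrt{e_K}\Big).$$
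By (11), if $\epsilon_0$ is small enough, then
$$(rE)'\ge r(G-C_1F), \tag{14}$$
where $C_1$ is an absolute constant and
$$F=\int_{|x|=r}W|w|\sqrt{e_K},\qquad G=\kappa\mathsf P+\frac{\mathsf P+\mathsf T+K\mathsf m}{4r}+\Lambda\beta1_{r<R}K\mathsf m .$$
Since $w,Dw\in L^2$, we have $\int_1^\infty rG<\infty$, and $rE(r)\to0$ along a sequence $r\to\infty$.

### 4.3 Absorbing the error

We claim that, for $r\ge1$,
$$\int_{I_r}F\lesssim\big(\Lambda^{-1/p}+o(1)\big)\int_{I_r^*}G+o(1)\,1_{\{r\text{ inner}\}}\int_{I_r^*}F. \tag{15}$$

Write $\nu=\nu(I_r^*)$ and $k=\sqrt{K(r)}\ge1$, and dilate by the factor $k$. The parameters $r,\ell$ become $kr,k\ell$, with $k\ell\ge1$. The function $W$ becomes $k^{-2}W(\cdot/k)$, so its $p$th power has integral $k^{d-2p}\nu\le\nu$ over the shell. By (13) and property 1, Proposition 2 applies whenever $1/(kr)\le\eta\le1$ and $|K/k^2-1|\lesssim\eta$ on $I_r^*$.

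*Outer $r$.* Here $k\approx1$. Apply part (a) with $\eta=\ell^{-2}+1/r$. By property 3, $\nu^{1/p}\le\nu^{1/2}=o(\sqrt{\ell/r})$ and $\ell^{-3/2}r^{-1/2}\lesssim1/r$. Hence
$$\int_{I_r}F\le o(1)\int_{I_r^*}\Big(\frac{\mathsf P}\ell+\frac{\mathsf m}r\Big)\le o(1)\int_{I_r^*}G .$$

*Inner $r$.* Here $\nu(k\ell)^2=\nu K(r)/U(r)=o(1)$. Apply part (b) with $\eta=\Lambda\nu+\ell/r$ and undo the dilation:
$$\int_{I_r}F\lesssim\big(\Lambda^{-1/p}+o(1)\big)\int_{I_r^*}\Big(\frac{\mathsf P}\ell+\frac{k^2\mathsf m}r+\frac{\Lambda\nu k^2\mathsf m}\ell\Big)+o(1)\int_{I_r^*}F .$$
The first two terms in the bracketed integrand are $\lesssim G$. For the third, $|(\sqrt{\mathsf m})'|\le\sqrt{\mathsf P}$ gives
$$\mathsf m(s)\lesssim\mathsf m(s')+\ell\int_{I_r^*}\mathsf P\qquad(s,s'\in I_r^*).$$
Integrate against $\beta(s')\,ds'$ and average in $s$:
$$\frac{\Lambda\nu k^2}\ell\int_{I_r^*}\mathsf m\lesssim\Lambda k^2\int_{I_r^*}\beta\mathsf m+\Lambda\nu(k\ell)^2\int_{I_r^*}\frac{\mathsf P}\ell\lesssim\int_{I_r^*}G .$$
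This proves (15).

### 4.4 Conclusion

By property 1, we can cover $[1,\infty)$ by intervals $I_r$, $r\ge1$, whose enlargements $I_r^*\subset[1/2,\infty)$ have bounded overlap. Multiply (15) by $r$ and sum. The last terms contribute at most $o(1)\int_{1/2}^RrF$, which is finite; the part with $r\ge1$ can be absorbed. Choosing first $\Lambda$ and then $R$ large, we get
$$C_1\int_1^\infty rF\le\frac12\int_1^\infty rG+C\int_{1/2}^1(F+G).$$
Integrating (14) now yields
$$\int_{|x|>1}|w|^2\le4\int_1^\infty rG\lesssim|E(1)|+\int_{1/2}^1(F+G).$$

On $[1/2,2]$ we have $cR^{1/4}\le\kappa\approx\sqrt K\lesssim R^{1/4}$, with $c>0$ independent of $R$. Since $\phi$ decreases, the right side above is at most $C_uR\,\phi(1)^{-2}$, with $C_u$ independent of $R$. Therefore
$$\int_{|x|>2}|u|^2\le C_uR\,\frac{\phi(2)^2}{\phi(1)^2}\le C_uR\exp(-2cR^{1/4})\longrightarrow0 .$$
So $u$ vanishes for $|x|>2$. The hypotheses are translation invariant, so $u$ vanishes outside every ball of radius $2$. Hence $u=0$. ∎

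## 5. Proof of Theorem B

Fix $d\ge2$ and an integer $k>m+d/2$. Constants $C$ may depend on $d$ and $k$. We write $O(R^{-\infty})$ for a quantity that is $O(R^{-M})$ for every $M$.

We first build one magnetic ring that almost traps a wave. We then show that small errors inside a ring can be removed exactly by changing its field. Finally we nest infinitely many rings.

### 5.1 One ring

Let $R$ be a large integer and $\delta=R^{1/3}$. Use cylindrical coordinates $(r,\theta,z)$ with $z\in\mathbb R^{d-2}$, and put $y=(r-R,z)$. Set $t=|y|$ if $d\ge3$, and $t=r-R$ if $d=2$. Thus $\{t<\delta\}$ is a solid torus, or a disc when $d=2$.

Fix a smooth nondecreasing $\vartheta$ equal to $0$ on $(-\infty,2]$ and to $1$ on $[3,\infty)$. Put
$$N_-=R,\qquad N_+=R+\lceil\delta\log^2R\rceil,\qquad\psi=N_-+(N_+-N_-)\vartheta(t/\delta).$$
Let $f>0$ be the $L^2$-normalized Dirichlet ground state of $-\Delta+\psi^2/r^2$ in $\{t<\delta\log R\}$, with eigenvalue $\lambda$. It does not depend on $\theta$.

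On this domain the function $\psi^2/r^2-1$ is:

- at least $-C\delta^{-2}$ everywhere;
- $O(\delta^{-2})$ for $|t|\le2\delta$;
- comparable to $\delta^{-2}\log^2R$ for $t\ge3\delta$;
- at least $2|t|\delta^{-3}$ for $t<0$, when $d=2$.

A test function supported in $|t|<2\delta$ shows that $\lambda=1+O(\delta^{-2})$. It follows that at least half the mass of $f$ lies in $|t|\le C\delta$. Apply Harnack's inequality along chains of $O(\log R)$ balls of radius $\delta/\log R$ in the $y$ variable. This gives
$$f\ge R^{-C}\quad\text{on }\Omega:=\{\delta<t<4\delta\}. \tag{16}$$
By interior estimates, the derivatives of $f$ are bounded on $\Omega$. By Agmon's estimate, $f$ and its derivatives are $O(\exp(-c\log^2R))=O(R^{-\infty})$ where $\frac13\delta\log R\le t\le\frac12\delta\log R$.

Dilate by $\sqrt\lambda$, so that the eigenvalue becomes $1$. This changes lengths by a factor $1+o(1)$ and leaves the integers $N_\pm$ unchanged. We keep the notation. On $\Omega$, with $A_0=\psi\,d\theta$, we then have
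$$-D_{A_0}^2f=f,\qquad|dA_0|\lesssim R^{-1}\log^2R,\qquad|\Omega|\approx R^{(d+2)/3}. \tag{17}$$

Inside the ring, $u^-=fe^{iN_-\theta}$ solves $\Delta u^-+u^-=0$ in $\{t<2\delta\}$.

Outside, take a cutoff $\chi(t)$ equal to $1$ for $t\le\frac13\delta\log R$ and to $0$ for $t\ge\frac12\delta\log R$. Let $\Phi$ be a real radial fundamental solution of $\Delta+1$; it is locally integrable and bounded at infinity. On $\{t>3\delta\}$ put
$$u^+=\chi fe^{iN_+\theta}-\Phi*\big[1_{t>3\delta}(\Delta+1)(\chi fe^{iN_+\theta})\big].$$
Then $\Delta u^++u^+=0$ there, and
$$u^+=\chi fe^{iN_+\theta}+O(R^{-\infty}) \tag{18}$$
uniformly, with all derivatives. By symmetry, $u^+$ is $e^{iN_+\theta}$ times a real function of $y$. So its current $\operatorname{Im}(\overline{u^+}\nabla u^+)$ has zero flux through $\{t=4\delta\}$.

### 5.2 Exact correction

**Lemma 3.** *There is $M_0=M_0(d,k)$ such that the following holds for large $R$. Let $\tilde u\in C^\infty(\overline\Omega)$ satisfy $\|\tilde u-f\|_{C^{k+2}}\le R^{-M_0}$. Suppose that $-D_{A_0}^2\tilde u=\tilde u$ near $\partial\Omega$, and that $J_0=\operatorname{Im}(\overline{\tilde u}D_{A_0}\tilde u)$ has zero total flux through $\partial\Omega$. Then there are $u$ and a real $A$ with $-D_A^2u=u$ in $\Omega$, such that $u-\tilde u\in H_0^{k+2}(\Omega)$ and $A-A_0\in H_0^k(\Omega)$ have norms at most $1/R$.*

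*Proof.* We use Bogovskiĭ's operator [G, §III.3]. On a bounded connected smooth domain, the divergence has a linear right inverse on mean-zero functions which is bounded from $H_0^j$ to $H_0^{j+1}$ for all $j\ge0$. By a partition of unity, the same holds on the product of such a domain with a circle.

In the variables $(\theta,y/\delta)$, the set $\Omega$ is a fixed product of this kind. Its cross-section is an annulus or an interval. By this and (16), all linear operators below have norm at most $R^C$, with $C$ independent of $M_0$.

Write $\tilde u=f_0e^{i\Theta}$ with $f_0>0$ and $\Theta$ small. For $F>0$ and a real vector field $J$, the pair $u=Fe^{i\Theta}$, $A=J/F^2-\nabla\Theta$ solves $-D_A^2u=u$ exactly when
$$\operatorname{div}J=0,\qquad\mathcal N(F,J):=-\Delta F+|J|^2F^{-3}-F=0. \tag{19}$$

The function $\operatorname{div}J_0$ is compactly supported and has mean zero. Hence there is a divergence-free $J_1$ with $J_1-J_0\in H_0^k$ of norm at most $R^{C-M_0}$. We look for
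$$F=f_0+f\alpha,\qquad J=J_1+I,\qquad rI^\theta=\operatorname{div}_yG,\qquad rI^y=-\partial_\theta G,$$
with $\alpha\in H_0^{k+2}$ and $G\in H_0^{k+1}$. Here $I^\theta,I^y$ are the coordinate components of $I$. Then $I\in H_0^k$ and $\operatorname{div}I=0$. Since $H^k$ is an algebra, $\mathcal N$ is a smooth map from small $(\alpha,G)$ to $H_0^k$.

The linearization of $\mathcal N$ at the exact solution $(f,f^2A_0)$ is
$$\mathcal L(\alpha,G)=-f^{-1}\operatorname{div}(f^2\nabla\alpha)-\frac{4\psi^2}{r^2}f\alpha+\frac{2\psi}{rf}\operatorname{div}_yG .$$
Set
$$\gamma=\frac{f^2\alpha}{r\psi},\qquad\tilde G=rf^2\big(\psi^{-1}\nabla_y\alpha-\alpha\nabla_y\psi^{-1}\big)-2G .$$
Then
$$-\frac{rf}\psi\mathcal L=(\partial_\theta^2+\Xi)\gamma+\operatorname{div}_y\tilde G,\qquad\Xi(y)=4\psi^2+\frac{r\psi}{f^2}\operatorname{div}_y(rf^2\nabla_y\psi^{-1}).$$
To construct a right inverse of $\mathcal L$, we solve
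$$(\partial_\theta^2+\Xi)\gamma+\operatorname{div}_y\tilde G=h\in H_0^k,\qquad\gamma\in H_0^{k+2},\quad\tilde G\in H_0^{k+1}. \tag{20}$$

Fix a bump function $b(y)$ with nonzero integral. Two applications of Bogovskiĭ's operator in $(\theta,y)$ give
$$h=cb+\partial_\theta g+\operatorname{div}_yG_1,\qquad g=c'b+\partial_\theta\gamma_1+\operatorname{div}_yG_2,$$
with constants $c,c'$, with $g,G_1\in H_0^{k+1}$, and with $\gamma_1,G_2\in H_0^{k+2}$. So $(\gamma_1,G_1+\partial_\theta G_2)$ solves (20) up to the smoother remainder $h_1=cb-\Xi\gamma_1\in H_0^{k+2}$.

We have $\Xi=4N_-^2$ for $t<2\delta$ and $\Xi=4N_+^2$ for $t>3\delta$. These values differ. So some linear combination $b_1(y)$ of two bumps, one in each region, satisfies $\int b_1\,dy=1$ and $\int\Xi b_1\,dy=-1$. Solve $v''-v=\int h_1\,dy$ on the circle. Then $v\in H^{k+4}$, and
$$h_1-(\partial_\theta^2+\Xi)(vb_1)\in H_0^{k+2}$$
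has zero $y$-integral for each $\theta$. Bogovskiĭ's operator in $y$ alone, which commutes with $\partial_\theta$, writes it as $\operatorname{div}_yG_3$ with $G_3\in H_0^{k+2}$. This solves (20).

Thus $\mathcal L$ has a right inverse $\mathcal R$ of norm at most $R^C$. Let $\Psi(h)$ be the value of $\mathcal N$ at $(\alpha,G)=\mathcal Rh$. For $M_0$ large and $\|h\|_{H^k}\le R^{-M_0/2}$,
$$\|\Psi(0)\|\le R^{C-M_0},\qquad\|\Psi'(h)-\mathrm{Id}\|\le R^{C-M_0/2}.$$
So $h\mapsto h-\Psi(h)$ is a contraction of this ball in $H_0^k$. Its fixed point solves (19). Since $J_0/f_0^2-\nabla\Theta=A_0$, the stated bounds follow. ∎

### 5.3 Nesting the rings

Take $R_1$ large and $R_{j+1}=R_j^4$. Translate ring $j$ so that the origin lies on its circle $\{t_j=0\}$. Since $\delta_{j+1}\approx R_j^{4/3}$,
$$\{t_j\le\delta_j\log R_j\}\subset\{|x|\le3R_j\}\subset\{t_{j+1}<\delta_{j+1}/2\}. \tag{21}$$
In particular, the sets $\Omega_j$ are disjoint and tend to infinity.

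Let $c_1=1$ and $|c_{j+1}|=R_j^{-M_0-1}|c_j|$. Define solutions of the free Helmholtz equation by
$$U_0=u_1^-\quad\text{on }O_0=\{t_1<2\delta_1\},$$
$$U_j=c_ju_j^++c_{j+1}u_{j+1}^-\quad\text{on }O_j=\{t_j>3\delta_j,\ t_{j+1}<2\delta_{j+1}\}.$$

Consider the flux of the current of $U_j$ through $\{t_j=4\delta_j\}$. The flux of $u_j^+$ is zero. So is the flux of $u_{j+1}^-$, because it solves the Helmholtz equation in the whole enclosed region. The cross term has the form $\operatorname{Im}(\bar c_jc_{j+1}z_j)$ for some $z_j\in\mathbb C$. We choose the argument of $c_{j+1}$ so that it vanishes.

By the divergence theorem, the flux of $U_j$ through $\{t_{j+1}=\delta_{j+1}\}$ is then zero as well. This also holds for $j=0$.

On the collars $\delta_j<t_j<2\delta_j$ and $3\delta_j<t_j<4\delta_j$ of $\Omega_j$ consider, respectively,
$$c_j^{-1}e^{-iN_{j,-}\theta_j}U_{j-1}\qquad\text{and}\qquad c_j^{-1}e^{-iN_{j,+}\theta_j}U_j .$$
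Both solve the equation with potential $A_{0,j}$. By (18) and (21), the first equals $f_j+O(R_j^{-\infty})$, because $R_j$ is a fixed power of $R_{j-1}$. The second equals $f_j+O(R_j^{-M_0-1})$, because $u_{j+1}^-$ and its derivatives are bounded there. Both estimates hold in $C^{k+2}$.

Interpolate between these two functions and $f_j$, using cutoffs in the collars. The result satisfies the hypotheses of Lemma 3. Apply the lemma and multiply the solution by $c_j$.

We now have exact solutions on every $\Omega_j$, and the free solutions $U_j$ in between. They match across $\partial\Omega_j$ in $H^{k+2}$, and their potentials match in $H^k$, after the gauge transformations $e^{iN_{j,\pm}\theta_j}$. These transformations are single-valued because $N_{j,\pm}$ are integers. They define a smooth Hermitian line bundle over $\mathbb R^d$, which is trivial since $\mathbb R^d$ is contractible. In a global trivialization we obtain
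$$A\in H^k_{\rm loc}\subset C^m,\qquad u\ne0,\qquad-D^2u=u\ \text{ on }\mathbb R^d .$$

We have $\|u_j^-\|_2\lesssim1$. By (18) and $|O_j|\le R_j^C$, also $\|u_j^+\|_{L^2(O_j)}\lesssim1$. Since $\sum|c_j|<\infty$, it follows that $u\in L^2$. For $A\in C^1$ the operator $-D^2$ is essentially self-adjoint on $C_c^\infty$ [LS]. Hence $u$ is an eigenfunction of $H_{A,0}$.

The field vanishes outside $\bigcup_j\Omega_j$. By (17), Lemma 3 and Sobolev embedding, $|B|\lesssim R_j^{-1}\log^2R_j$ on $\Omega_j$. Therefore $B\to0$ at infinity, and
$$\int|B|^s\lesssim_s\sum_jR_j^{(d+2)/3-s}\log^{2s}R_j .$$
For every $s>(d+2)/3$ this sum is finite, and it tends to zero as $R_1\to\infty$. So does $\|B\|_\infty$. Finally, $B$ vanishes on arbitrarily large balls, so the spectrum is $[0,\infty)$ by Weyl's criterion. ∎
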